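\documentclass[10pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\title{Betti numbers and the minimal model program with scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14E30; Secondary 14E18, 14C15}
\keywords{cone theorem, effective termination, flips, loop spaces, jet schemes}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbf R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
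\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective variety, and let $b$ be the sum of its even Betti numbers. If $\dim X\le 6$, we prove that the minimal model program with scaling of a general ample divisor ends after at most $10b$ steps. In arbitrary dimension, at most $10b$ steps fail to be isomorphisms in codimension three. If the models have only isolated singularities, or quotients of complete intersection singularities, there are at most $(\dim X+1)b$ steps in all. The proof uses equivariant Chow groups of a loop space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper bounds the number of extremal contractions in a minimal model program by the topology of the variety from which the program starts. The method is an intersection theory on a loop space common to all the models. It uses the cone theorem and the existence of flips \cite{BCHM}, but no termination or abundance theorem.

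In \cite{Fu}, Fujino extends Mori's cone theorem to quasi-log schemes and states three conjectures. The two on extremal rational curves have since been settled (see \cite{FH} and \cite{FJLR}). The third, \cite[Conjecture 14.1]{Fu}, is the termination of flips. Behind it lies the question of how many times in succession the cone theorem can be applied. For threefolds there is a quantitative answer.

\begin{thm}[\cite{CH}, \cite{CZ}]
The length of a minimal model program starting from a smooth projective threefold is bounded in terms of its Picard number.
\end{thm}

The proof depends on the explicit study of three-dimensional flips. To state our results in higher dimensions we need some terminology.

\begin{defn}
Let $X$ be a smooth complex projective variety of dimension $n$. Let $N^k(X)$ be the $\Q$-vector space of cycles of codimension $k$ modulo numerical equivalence, and set
\[
b(X)=\sum_k\dim N^k(X)\le\sum_k b_{2k}(X).
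\]
An ample $\mathbb R$-divisor is \emph{general} if its coordinates in a basis of $N^1(X)$ are linearly independent over $\Q$. A terminal variety is \emph{lciq} at a point if its index one cover is a local complete intersection there.
\end{defn}

Throughout the introduction,
\begin{equation}\label{mmp}
X=X_0\dashrightarrow X_1\dashrightarrow X_2\dashrightarrow\cdots
\end{equation}
is the $K_X$-minimal model program with scaling of a general ample divisor. Its \emph{steps} are its flips and divisorial contractions. Our first result is the following.

\begin{thm}[Effective termination]\label{six}
If $\dim X\le6$, then \eqref{mmp} reaches a minimal model or a Mori fiber space after at most $10\,b(X)$ steps.
\end{thm}

The bound does not depend on the ample divisor, and no assumption is made on the Kodaira dimension. Linear growth is optimal: an abelian variety blown up at $k$ points needs $k$ steps, and each point adds $n-1$ to $b(X)$. The next two theorems hold in every dimension.

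\begin{thm}[Codimension three]\label{three}
At most $10\,b(X)$ steps of \eqref{mmp} fail to be isomorphisms in codimension three.
\end{thm}

\begin{thm}\label{isolated}
If each $X_i$ is lciq outside a finite set, then \eqref{mmp} has at most $(n+1)b(X)$ steps.
\end{thm}

All three come from one statement. Write the $i$-th step as
\[
X_i\xrightarrow{\ \varphi_i\ }Z_i\xleftarrow{\ \varphi_i^+\ }X_{i+1},
\]
where $\varphi_i^+$ is the identity for a divisorial contraction. Let $F_i$ and $F_i^+$ be the exceptional loci of $\varphi_i$ and $\varphi_i^+$.

\begin{thm}\label{main}
Let $c\ge1$. Each of the following conditions holds for at most $(c+2)b(X)$ indices $i$.
\begin{itemize}
\item[(i)] $F_i$ has a component of codimension at most $c$, and $X_i$ is lciq in codimension $c$.
\item[(ii)] $F_i^+$ has a component of codimension at most $c$, and $X_{i+1}$ is lciq in codimension $c$.
\end{itemize}
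\end{thm}

We compare this with earlier work. Termination with scaling, without a bound, has recently been announced in all dimensions (see \cite{OA} and \cite{HH}). Hashizume \cite{Ha} proves termination for klt pairs with big boundary. Han, Liu and Zhuang \cite{HLZ} bound the length of programs of general type in dimension at most five, in terms of topological invariants together with local volumes.

The closest result is that of Ji \cite{Ji}. For any sequence of flips starting from a projective $\Q$-factorial Gorenstein terminal variety, he proves termination in codimension three, and hence termination in dimension at most six. His argument is lexicographic and gives no bound. We pass from codimension three to dimension six as he does. We know of no earlier purely topological bound in dimension five or six.

Here is the idea of the proof of Theorem \ref{main}. The torus bundles over the $X_i$ attached to the ample divisor and to $K_X$ share an affine open set $U$. We define a Chow group of the loop space of $U$, equivariant for loop rotation and graded by log discrepancy. We then study a vector space $E$ of linear forms on it.

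The loop space is a union of translates of the arc space of the bundle over $X$. Since $X$ is smooth, this gives $\dim E\le(c+2)b(X)$. The grading is essential here, and it helps only because the program moves in the direction of $K_X$. On the other hand, taking degrees on $X_i$ gives an element of $E$ whose support remembers the place of $X_i$ in the program. The steps counted in Theorem \ref{main} therefore give strict inclusions in two flags in $E$.

Several ingredients are borrowed. The finite-dimensional models are Drinfeld's \cite{Dr}. The factorization of loop spaces is due to Kapranov and Vasserot \cite{KV}; see also \cite{Bu} for loop spaces in mirror symmetry. The view of the equivariant homology of a loop space as a module of finite rank goes back to Givental \cite{Gi}. Its expected relation with the minimal model program appears, in terms of quantum cohomology, in \cite{GW}, \cite{HL} and \cite{Ir}. We use no Gromov--Witten theory.

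Our results fall short of \cite[Conjecture 14.1]{Fu}, since they concern only programs with scaling that start from a smooth variety. For $n\ge7$ we also do not prove the following.

\begin{conj}\label{conj}
In every dimension, \eqref{mmp} has at most $(n+1)b(X)$ steps.
\end{conj}

Section \ref{s2} constructs the torus bundles. Section \ref{s3} defines the Chow groups of loops, and Section \ref{s4} compares them with those of jet schemes. Section \ref{s5} bounds $\dim E$. Section \ref{s6} constructs elements of $E$ and proves the theorems above. Section \ref{s7} isolates what is missing for Conjecture \ref{conj}.

\section{Preliminaries}\label{s2}

The ground field is $\mathbb C$, and Chow groups have rational coefficients. A divisor and its birational transforms are denoted by the same letter. We write $J_mV$ for the scheme of $m$-jets of $V$, where $m\le\infty$.

\subsection{Equivariant Chow groups}

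Let a torus $\G$ act on a variety $Y$. By \cite[Theorem 2.1]{Br}, $\CH_\G(Y)$ is generated, over the symmetric algebra of the characters, by the invariant subvarieties $C$. The relations are
\begin{equation}\label{brion}
\dv_C(\phi)=\wt(\phi)[C],
\end{equation}
where $\phi$ is a semi-invariant rational function on $C$ of weight $\wt(\phi)$. If the action is proper with geometric quotient $Y/\G$, then $\CH_\G(Y)\simeq\CH(Y/\G)$ by \cite[Theorem 3]{EG}.

\subsection{Torus bundles}

It is enough to prove Theorem \ref{main} for a finite part $X_0\dashrightarrow\cdots\dashrightarrow X_L$ of \eqref{mmp}. We fix one and write $K=K_X$.

\begin{lem}\label{line}
There are a divisor $H$ on $X$ with $H\pm K$ very ample and rational numbers $0<s_0<\dots<s_L$ such that the divisors $D_j=H+s_jK$ have the following properties.
\begin{itemize}
\item[(i)] $D_j$ is ample on $X_j$.
\item[(ii)] $-D_j$ is $\varphi_i$-ample for $j>i$, and $\varphi_i^+$-ample for $j\le i$.
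\end{itemize}
\end{lem}

\begin{proof}
First let $H$ be the given general ample divisor, and let $s_0>0$ be small. Suppose that $H+s_iK$ is ample on $X_i$, and let $s>s_i$ be the largest number such that $H+sK$ is nef on $X_i$. By the cone theorem, the face $(H+sK)^\perp$ is spanned by finitely many $K$-negative rational rays.

Let $C$ and $C'$ be generators of two such rays with $K\cdot C=K\cdot C'=-1$. Then $H\cdot(C-C')=0$. Since $H$ is general and $N^1(X)\to N^1(X_i)$ is surjective, $C\equiv C'$. So the face is the ray contracted by $\varphi_i$, and $H+sK$ comes from an ample class on $Z_i$. Hence $H+s_{i+1}K$ is ample on $X_{i+1}$ for a rational $s_{i+1}$ slightly larger than $s$. Property (ii) holds because $D_j\equiv(s_j-s)K$ over $Z_i$.

Both properties are open in $H$. We may thus make $H$ rational, and then multiply $H$ and all $s_j$ by a large divisible integer.
\end{proof}

Let $s$ be a rational number close to $s_i$, and let $m_0$ be sufficiently divisible. By Lemma \ref{line} (ii) and the negativity lemma,
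\begin{equation}\label{sections}
H^0(X,m_0(H+sK))=H^0(X_i,m_0(H+sK)),
\end{equation}
and these sections vanish on every divisor contracted by $X\dashrightarrow X_i$.

Put $\T=\mathbb G_m^2$, $N=n+2$, and
\[
V_i=\Spec_{X_i}\bigoplus_{(a,a')\in\mathbb Z^2}\cO_{X_i}(aH+a'K).
\]
This is a quasi-affine $\T$-variety of dimension $N$, the action is proper, and the geometric quotient is $X_i$. The map $V_0\to X$ is a principal bundle. A section of $aH+a'K$ on $X$ is a regular function on every $V_i$. We call it a \emph{homogeneous function} of weight $a\lambda_H+a'\lambda_K$.

\begin{lem}\label{bundle}
\begin{itemize}
\item[(i)] Each $V_i$ is terminal. There is an $N$-form $\omega$ of weight $-\lambda_K$ that generates the canonical sheaf of every $V_i$.
\item[(ii)] $V_i$ is a local complete intersection over the lciq locus of $X_i$.
\item[(iii)] $X_i$ is lciq in codimension three.
\end{itemize}
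\end{lem}

\begin{proof}
The variety $X_i$ is terminal and $\Q$-factorial. Locally on $X_i$, trivialize multiples of $H$ and $K$, and let $X'\to X_i$ be the resulting abelian cover. It is \'etale in codimension one, so $X'$ is terminal. Moreover, $X'\times\T$ is an \'etale cover of the corresponding part of $V_i$.

Choose a rational $n$-form on $X$. Multiply its pull-back by the invariant form along the fibers, and divide by the rational function of weight $\lambda_K$ that it defines. The result $\omega$ has no zeros or poles on any $V_i$. This proves (i).

A local complete intersection that is regular in codimension two has no ramified normal covers that are \'etale in codimension one \cite[X, 3.4]{SGA}. So, over the lciq locus, $X'$ is locally \'etale over the index one cover. This gives (ii).

Gorenstein terminal threefold singularities are hypersurface singularities \cite{Re}. Cutting the index one cover by general hyperplanes gives (iii).
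\end{proof}

Choose a nonzero section $\Delta$ of a multiple of $H$ such that $X^\circ=\{\Delta\ne0\}$ has \'etale coordinates, maps isomorphically into every $X_i$, and trivializes $H$ and $K$. Put $U=X^\circ\times\T$. Since $X^\circ$ is affine, its complement in $X_i$ is a divisor, and so
\[
U=\{\Delta\neq0\}\subset V_i\quad\text{for every $i$}.
\]
Fix \'etale coordinates $x=(x_1,\dots,x_N)$ on $U$. The components of $V_0\setminus U$ are called the \emph{boundary divisors}.

\section{On loop spaces}\label{s3}

\subsection{Loops with moving points}

For a monic polynomial $p\in R[t]$, let $\Lambda_p$ be the $p$-adic completion of $R[t]$.

\begin{defn}
Let $\cN_d$ be the functor of pairs $(q,\gamma)$, where $q$ is monic of degree $d$ and $\gamma\in U(\Lambda_p[1/p])$ with $p=tq$. Define $\cD_d$ in the same way with $p=q$. The points of $\cN_0$ are called \emph{loops}.
\end{defn}

Over an algebraically closed field, $\gamma$ consists of one loop at each root of $p$. These are its \emph{germs}. Bounding the pole orders of a fixed set of generators of $\cO(U)$ defines an affine scheme, which we call a \emph{bounded part}.

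The rule $q\mapsto t^jq$ gives a closed immersion $\iota_j\colon\cN_{d-j}\to\cN_d$. On the open set where $tq_1$ and $q_2$ are coprime, the Chinese remainder theorem gives a map
\begin{equation}\label{fact}
\cN_j\times\cD_{d-j}\dashrightarrow\cN_d,\qquad q=q_1q_2.
\end{equation}
It is a base change of the multiplication of coprime polynomials, so it is \'etale. It identifies $\{q_1=t^j\}$ with $\{\ord_0q=j\}$.

\begin{lem}[cf.~\cite{Dr}]\label{model}
For $m\gg0$, a bounded part of $\cN_d$ or $\cD_d$ is isomorphic to $B\times\mathbb A^\infty$. Here $B$ is of finite type and quasi-finite over the affine space of the data $(q,\,x\bmod p^m)$. The coordinates on $\mathbb A^\infty$ are the remaining coefficients of $x(\gamma)$.
\end{lem}

\begin{proof}
Write $U=\{\Phi(x,y)=0\}$ with $\partial\Phi/\partial y$ a square matrix that is invertible on $U$. On a bounded part, its inverse and all the derivatives of $\Phi$ have bounded poles.

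For $m\gg0$, Newton's method therefore lifts each translation $x\mapsto x+\xi$, $\xi\in p^m\Lambda_p^N$, to a unique $p$-adically small change of $y$. This is a free action. The locus $B$ where the $p$-adic expansion of $x$ stops before $p^m$ is a slice for it.

On $B$, Newton's iteration expresses every coefficient of $y$ as a polynomial in $q$, $x$ and finitely many coefficients of $y$. Thus $B$ is of finite type. Quasi-finiteness holds because $x$ is \'etale.
\end{proof}

We will need an auxiliary factor. In what follows, $S$ is a smooth projective variety, possibly a point.

\begin{defn}
A point $\nu$ of $S\times\cN_d$ is \emph{stable} if, for $m\gg0$, it is the generic point of $B'\times\mathbb A^\infty$ for a subvariety $B'\subset S\times B$. Its \emph{degree} is
\[
\deg\nu=N\deg(p^m)-\dim B'-\ord_\nu(dx/\omega).
\]
Here $dx=dx_1\wedge\dots\wedge dx_N$, and $\ord_\nu$ is the sum of the orders at all the germs. The degree does not depend on $m\gg0$ and is preserved by $\iota_j$.
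\end{defn}

Local rings of bounded parts at stable points are noetherian. Divisors, tame symbols and proper push-forwards on the closures of stable points are computed on the varieties $B'$, and they obey the usual rules.

\begin{lem}\label{degree}
\begin{itemize}
\item[(i)] The degree increases by one under specialization in codimension one.
\item[(ii)] Let $\nu_0\in S\times\cN_0$ be the germ of $\nu$ at $0$, and let $\nu_a\in\cN_0$ be its germs at the other roots. Then
\[
\deg\nu\ge\deg\nu_0+\sum_{a\ne0}(\deg\nu_a-1).
\]
Equality holds exactly when the germs and the nonzero roots vary independently, the roots being generic.
\item[(iii)] Let a stable point $\eta\in S\times\cN_0$ be an arc on a variety $V\supset U$, with truncations $\eta_l\in S\times J_lV$. Let $\mathfrak n\omega$ be the image of $\Omega_V^N$ in the sheaf of rational forms. Then, for $l\gg0$,
\[
\deg\eta=(l+1)N-\dim\overline{\eta_l}-\ord_\eta\mathfrak n.
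\]
\end{itemize}
\end{lem}

\begin{proof}
The number $\ord_\nu(dx/\omega)$ is the total residue of the logarithmic derivative of a unit. It is an integer-valued regular function, hence locally constant. This gives (i). Assertion (ii) is the subadditivity of transcendence degree.

Assertion (iii) is a form of the change of variables formula \cite{DL}. To check it, let $s\in S$ be the image of $\eta$. The derivations of $\kappa(\eta)$ over $\kappa(s)$ form a subspace of $\gamma^*T_U$ that is commensurable with a lattice. In characteristic zero, transcendence degrees are computed by derivations. Thus both formulas give the relative codimension of this subspace in a lattice on whose determinant $\omega$ has order zero, minus $\trdeg\kappa(s)$.
\end{proof}

In particular, suppose that $S$ is a point and that $\eta$ is an arc on a smooth model. Then $\deg\eta$ is its codimension in the arc space plus the order of $\omega$ along it.

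Let $\Omega_d$ be the following reduced cycle on $\cD_d$. At its generic points, the germs are generic arcs on $V_0$ transversal to boundary divisors. They are placed at distinct generic roots, and $q$ is the divisor of $\Delta(\gamma)$. For a stable point $\eta\in S\times\cN_0$, let $\eta*\Omega_d$ be the closure in $S\times\cN_d$ of $\eta\times\Omega_d$, embedded by \eqref{fact} with $j=0$. By Lemma \ref{degree}, its components have degree $\deg\eta$.

\begin{defn}
Let $\alpha$ be an element of $\kappa(\eta)^*$ or of $K_2(\kappa(\eta))$. Take its residue (divisor or tame symbol) on $\eta*\Omega_d$. Let $\partial_d\alpha$ be the part supported on $\{q=t^d\}\simeq S\times\cN_0$, and put $\partial\alpha=\sum_{d\ge0}\partial_d\alpha$.

We write $\eta\leadsto\eta'$ if $(t^d,\eta')$ is a point of codimension one of some $\eta*\Omega_d$. Then $\deg\eta'=\deg\eta+1$.
\end{defn}

\begin{lem}\label{square}
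The residue of $\alpha$ on $\eta*\Omega_d$ is $\sum_{j\le d}\iota_j(\partial_j\alpha*\Omega_{d-j})$. Consequently $\partial\partial=0$.
\end{lem}

\begin{proof}
The \'etale map \eqref{fact} pulls $\eta*\Omega_d$ back to $(\eta*\Omega_j)\times\Omega_{d-j}$. Indeed, this is clear over $q(0)\ne0$, and \'etale pull-back commutes with closure. Since $\alpha$ comes from the first factor, the part of its residue whose generic points satisfy $\ord_0q=j$ is $\iota_j(\partial_j\alpha*\Omega_{d-j})$.

Now take residues twice and keep the part on $\{q=t^d\}$. We obtain $\sum_{j+k=d}\partial_k\partial_j\alpha=0$.
\end{proof}

\begin{lem}\label{mono}
Suppose that $\eta\leadsto\eta'$ through a component of $\Omega_d$ whose germs meet the boundary divisors $P_1,\dots,P_u$, listed with repetitions. Then, for every homogeneous function $f$,
\[
\ord_{\eta'}f\ge\ord_\eta f+\sum_a\ord_{P_a}f.
\]
Moreover, $\ord_{\eta'}\Delta=\ord_\eta\Delta+d$.
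\end{lem}

\begin{proof}
After a finite base change, the roots $p_1,\dots,p_u$ are regular functions on the component. At its generic point, $f(\gamma)$ is divisible by $t^{\ord_\eta f}\prod_a(t-p_a)^{\ord_{P_a}f}$. This is a closed condition. For the last assertion, apply the same argument to $1/\Delta$.
\end{proof}

\subsection{Chow groups}

A cocharacter $\beta$ of $\T$ is a pair $(h,k)\in\mathbb Z^2$, where $h=\langle\lambda_H,\beta\rangle$ and $k=\langle\lambda_K,\beta\rangle$. Let $\tau^\beta$ be multiplication of $\gamma$ by $\beta(t)$. Since $t$ is a unit at the nonzero roots, $\tau^\beta$ commutes with $\partial$. Since $\omega$ has weight $-\lambda_K$,
\begin{equation}\label{shift}
\deg\tau^{(h,k)}\eta=\deg\eta-k.
\end{equation}

As $X$ is proper, every loop is $\tau^\beta$ of an arc on $V_0$ for a unique $\beta$, called its \emph{class}. The numbers $h\pm k$ are the minimal orders of the sections of $H\pm K$. By Lemma \ref{mono}, if $\eta\leadsto\eta'$, then their classes satisfy
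\begin{equation}\label{cone}
h'-h\ge|k'-k|.
\end{equation}

Fix a sufficiently divisible $m_0$, and put
\[
a_i(\eta)=\frac1{m_0}\min\{\ord_\eta f\mid f\in H^0(X,m_0D_i)\},\qquad
\cV_C=\{\eta\mid\min_ia_i(\eta)\le C\}.
\]
Stable arcs on $V_0$ have nonnegative degree. By \eqref{shift}, a stable loop of class $(h,k)$ and degree at most $M$, where $M\ge0$, has $k\ge-M$. Therefore
\begin{equation}\label{key}
a_i(\eta)\ge h+s_ik\ge h-s_LM\quad\text{for all $i$}.
\end{equation}
This inequality is where the direction of the program, namely $s_i\ge0$, is used.

A set of stable loops is \emph{closed} if it is defined by conditions $\ord f\ge e$ with $f$ homogeneous. It is \emph{admissible} if it is a difference of two closed sets and lies in some $\cV_C$.

For given $\alpha$, only finitely many terms of $\partial\alpha$ lie over an admissible set. Indeed, by \eqref{cone} and \eqref{key}, these terms have finitely many classes. They are thus translates of arcs on $V_0$ of bounded codimension. So $\ord\Delta$ is bounded on them, and Lemma \ref{mono} bounds $d$.

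Let $\G=\T\times\mathbb G_m$, where the second factor rescales $t$. If $f$ has weight $\chi$, the coefficient of $t^e$ in $f(\gamma)$ has weight $\chi+ez$. Put
\[
\R=\Q[\lambda_H,\lambda_K,z],\qquad \R_c=\R/\bigl(z-1,(\lambda_H,\lambda_K)^{c+1}\bigr).
\]

\begin{defn}
Let $\cV$ be admissible. We define $A(S\times\cV)$ as the free $\R$-module on the $\G$-invariant stable points of $S\times\cN_0$ over $\cV$, modulo the relations
\[
\partial\phi=\wt(\phi)\,\eta
\]
for semi-invariant $\phi\in\kappa(\eta)^*$. Terms not lying over $\cV$ are discarded. This module is graded, the variables having degree one.
\end{defn}

The terms of $\partial\phi$ are invariant, since $\G(\mathbb C)$ has no proper subgroup of finite index. By Lemma \ref{mono}, we have push-forward from closed subsets and restriction to their complements. Translations act semilinearly:
\begin{equation}\label{semilinear}
\chi\cdot\tau^\beta x=\tau^\beta\bigl((\chi-\langle\chi,\beta\rangle z)x\bigr)
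\end{equation}
for a character $\chi$ of $\T$ and a cycle $x$.

\begin{lem}[Localization]\label{local}
Let $\cV$ be admissible, let $f$ be a homogeneous function, and put $\cV(e)=\cV\cap\{\ord f\ge e\}$. For $e\ne0$, the map
\[
j_*\colon A(S\times\cV(e+1))\otimes\R_c\to A(S\times\cV(e))\otimes\R_c
\]
is bijective.
\end{lem}

\begin{proof}
Let $g$ be the coefficient of $t^e$ in $f(\gamma)$. It is regular on $\eta*\Omega_d$ for every $\eta$ over $\cV(e)$, and it cuts out $\cV(e+1)$. Put $g^!\eta=\partial g$ if $g(\eta)\ne0$, and $g^!\eta=\wt(g)\eta$ otherwise.

We check that $g^!$ respects the relation given by $(\eta,\phi)$. This is clear if $g(\eta)=0$, so assume $g(\eta)\ne0$. Let $n_{\eta'}(\cdot)$ be the coefficient of $\eta'$ in $\partial(\cdot)$, and let $\theta_{\eta'}$ be the component of $\partial\{\phi,g\}$ at $\eta'$. If $g(\eta')\ne0$, then $\theta_{\eta'}=g^{-n_{\eta'}(\phi)}$. In general, by bimultiplicativity, $\theta_{\eta'}$ is semi-invariant of weight
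\[
n_{\eta'}(g)\wt(\phi)-n_{\eta'}(\phi)\wt(g).
\]
By Lemma \ref{square}, $\sum\partial\theta_{\eta'}=0$. In $A(S\times\cV(e+1))$, this reads $g^!\partial\phi=\wt(\phi)\,\partial g$, as required.

Both $g^!j_*$ and $j_*g^!$ are multiplication by $\wt(g)=\wt(f)+ez$, which is a unit of $\R_c$.
\end{proof}

The projection $\pi$ that forgets $S$ defines $\pi_*\colon A(S\times\cV)\to A(\cV)$. Indeed, proper push-forward commutes with $*\,\Omega_d$, and with divisors by way of the norm.

A line bundle on $S$ defines an operator $c_1$ on $A(S\times\cV)$. It sends $\eta$ to $\partial\sigma$, where $\sigma$ is a rational section that generates the bundle at the image of $\eta$. It respects the relations by the tame symbol computation above, made in local trivializations.

\begin{defn}
Let $\overline A(\cV)$ be the quotient of $A(\cV)$ by the span of all elements $\pi_*(Px)$. Here $S$ is arbitrary, $x\in A(S\times\cV)$, and $P$ is a homogeneous linear combination of products of first Chern classes that is numerically trivial on $S$.
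\end{defn}

The operators $\pi_*$ and $c_1$ commute with push-forward from closed subsets, with restriction and with translations. Hence all of these pass to $\overline A$, and Lemma \ref{local} also holds for $\overline A$.

\section{On arcs of local complete intersections}\label{s4}

Fix $i$, and let $V\subset V_i$ be the preimage of the lciq locus. Let $\cA(V)\subset\cA(V_i)$ be the sets of stable loops that are arcs on $V$ and on $V_i$.

\begin{lem}\label{arcs}
The set $\cA(V_i)$ is cut out in $\{a_i\le0\}$ by finitely many conditions $\ord f\ge0$. The set $\cA(V)$ is the complement in $\cA(V_i)$ of a closed set. Boundary divisors contracted on $V_i$ do not contribute to $\partial$ on $\cA(V_i)$.
\end{lem}

\begin{proof}
After a ramified base change, every loop is $\tau^\beta$ of an arc on $V_i$, for a unique $\beta\in\Q^2$. Impose $\ord f\ge0$ on the sections \eqref{sections} for $s=s_i\pm\varepsilon$. This means $\langle\lambda_H+s\lambda_K,\beta\rangle\ge0$ for these two values of $s$. Together with $a_i\le0$, it is equivalent to $\beta=0$.

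The complement of $V$ is cut out by sections of multiples of $D_i$, which gives the second assertion. By Lemma \ref{mono} and the sentence containing \eqref{sections}, a contracted divisor strictly increases $a_i$.
\end{proof}

\begin{thm}\label{jets}
Let $\eta$ be a stable point of $S\times\cA(V)$. For $m\gg l\gg0$, the fiber of $S\times J_mV$ over $\eta_l$ is irreducible. Its closure $\eta^{(m)}$ has codimension $\deg\eta+\dim S$. For $\phi\in\kappa(\eta)^*$ and $m\gg0$,
\[
\dv_{\eta^{(m)}}(\phi)=(\partial\phi)^{(m)},
\]
where only the terms over $\cA(V)$ are kept on the right.
\end{thm}

\begin{proof}
The assertion is local. We may thus assume that $S$ is affine and that $V=\{f_1=\dots=f_r=0\}\subset\mathbb A^{N+r}$. Put $\codim\eta=\deg\eta+\dim S$.

\setcounter{step}{0}
\begin{step}\label{st1}
The pair $(V,\varepsilon\dv\Delta)$ is log canonical for some $\varepsilon>0$. By inversion of adjunction for local complete intersections \cite{EM}, so is $(\mathbb A^{N+r},\mathcal I_V^{\,r}\Delta^\varepsilon)$ near $V$. In terms of jets, this gives
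\[
\dim\{\gamma\in J_mV\mid\ord_\gamma\Delta\ge e\}\le(m+1)N-\varepsilon e\qquad(0\le e\le m+1).
\]
In particular, $J_mV$ is a complete intersection of dimension $(m+1)N$. Since $U$ is smooth, the order of the Jacobian ideal at points of bounded codimension in $S\times J_mV$ is bounded independently of $m\gg0$.
\end{step}

\begin{step}\label{st2}
We repeat the computation of \cite{DL} over an Artin ring. Let $\eta_l$ be a point of $S\times J_lV$ of Jacobian order $e\le l$. Let $(B,\mathfrak m)$ be an Artin quotient of its local ring, with $\mathfrak m^u=0$, and let $\gamma\in B[t]^{N+r}$ be the tautological jet.

For $l+e\le m\le\infty$, the fiber of $S\times J_mV$ over $\Spec B$ consists of the $\gamma+t^{l+1}\delta$ that satisfy $r$ equations modulo $t^{m-l}$. After linear changes over $B[[t]]$, these equations are
\[
t^{e_a}\delta_a+\rho_a+n_a(\delta)+t^{l+1}Q_a(\delta)=0\qquad(1\le a\le r).
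\]
Here $\sum e_a=e$, $\rho_a\in B[[t]]$, and $n_a$ is linear with coefficients in $\mathfrak m[[t]]$.

We have $l+1>e_a$ and $\mathfrak m^u=0$. So the terms of order at least $e_a$ can be solved uniquely, by successive substitution, for the coefficients of $\delta_a$ of order less than $m-l-e_a$. There remain $e$ equations. They are constant modulo $\mathfrak m$ and involve only coefficients of order at most $(u+1)e$. In particular they are the same for all large $m\le\infty$. We draw two conclusions.
\begin{itemize}
\item[(a)] The fiber over $\eta_l$ is nonempty if and only if $\eta_l$ lifts to an arc. It is then an affine space of dimension $(m-l)N+e$.
\item[(b)] The length of the fiber over $\Spec B$ at its generic point is the same for all large $m\le\infty$.
\end{itemize}

A stable point $\eta$ is the generic point of the fiber over $\eta_l$ for $l\gg0$. On a complete intersection, the ideal $\mathfrak n$ is the Jacobian ideal. So (a) and Lemma \ref{degree} (iii) prove the assertions on irreducibility and codimension.
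\end{step}

\begin{step}\label{st3}
Let $\cN_d(V)$ consist of the pairs $(q,\gamma)$ such that $\gamma\in V(\Lambda_{tq})$ and $\Delta(\gamma)$ is $q$ times a unit. It is locally closed in a bounded part of $\cN_d$. Let $\eta$ be stable with $\ord_\eta\Delta=d$, and let $O_\eta$ be the local ring of $S\times\cN_d(V)$ at $(t^d,\eta)$. By Weierstrass preparation, it agrees with the local ring of $S\times J_\infty V$ at $\eta$ modulo every power of the maximal ideal.

Since $V$ is terminal, a stable arc on $V$ centered in $\{\Delta=0\}$ has degree at least one. Equality holds only for the generic arc transversal to a divisor of $V$, as one sees on a resolution. By Lemma \ref{degree} (ii), every stable point $\nu$ of $S\times\cN_d(V)$ satisfies
\begin{equation}\label{ineq}
\deg\nu\ge\deg\nu_0\ge-\dim S.
\end{equation}
Let $\mathbf1$ be the generic point of $S\times\cA(V)$. Equality holds throughout \eqref{ineq} exactly at the generic points of $\mathbf1*\Omega_d$. At these points $\cN_d(V)$ is formally smooth, since all the germs are centered in the smooth locus. Therefore $\dim O_\eta\le\codim\eta$, and the fundamental cycle of $O_\eta$ in dimension $\codim\eta$ is $\mathbf1*\Omega_d$.
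\end{step}

\begin{step}\label{st4}
Let $\eta'\ne\eta$ be stable points with $\eta'$ in the Zariski closure $\overline\eta\subset S\times J_\infty V$. We claim that $\codim\eta'>\codim\eta$.

Apply Reguera's curve selection lemma \cite[Corollary 4.8]{Rg} to the preimages in $J_\infty(S\times V)$. It gives a morphism $\Spec k'[[\xi]]\to\overline\eta$, for some field $k'$, that sends the closed point to $\eta'$ and the generic point to some $\eta''\ne\eta'$. By Weierstrass preparation, it lifts to $\Spec O_{\eta'}$. So $\eta''$ is stable, and \eqref{ineq} gives $\codim\eta''<\codim\eta'$. Codimensions are nonnegative, so by repeating the argument we reach $\eta$.
\end{step}

\begin{step}\label{st5}
Call a sequence $g_1,\dots,g_j$ of functions on some $S\times J_lV$ \emph{proper} if, for each $j'\le j$, all stable common zeros of $g_1,\dots,g_{j'}$ have codimension at least $j'$.

By Steps \ref{st1} and \ref{st2}, such a sequence is regular on $S\times J_mV$ for $m\gg0$. Its zero scheme has cycle $\sum\ell_\zeta\zeta^{(m)}$, where $\zeta$ runs over the finitely many stable common zeros of codimension $j$, and $\ell_\zeta>0$.

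We claim that applying $\partial g_1,\dots,\partial g_j$ successively to $\mathbf1$ gives $\sum\ell_\zeta\zeta$. By \eqref{ineq}, the ideal $(g_1,\dots,g_j)$ has finite colength in $O_\zeta$. By Lemma \ref{square} and Step \ref{st3}, the coefficient of $\zeta$ is the $j$-dimensional multiplicity of this ideal. By Lech's formula, it equals
\[
\lim_{v\to\infty}v^{-j}\operatorname{length}O_\zeta/(g_1^v,\dots,g_j^v).
\]
By (b) and Nakayama's lemma, each of these lengths can be computed at $\zeta^{(m)}$ for $m$ large. The local ring there is Cohen--Macaulay, so the length is $v^j\ell_\zeta$. The case $v=1$ also shows that $\ell_\zeta$ does not depend on $m\gg0$. The claim follows.
\end{step}

\begin{step}
Put $j=\codim\eta$. By Step \ref{st4} and prime avoidance, there is a proper sequence $g_1,\dots,g_j$ vanishing at $\eta$. Then $\eta$ is one of the points $\zeta$.

By Step \ref{st4} again, there is a function $w$ that vanishes at all the other $\zeta$ but not at $\eta$. There is also a function $w'$ that vanishes at $\eta$ but at none of the others. Write $\phi=g/g'$, and apply Step \ref{st5} to the two proper sequences obtained by appending $gw+w'$ and $g'w+w'$. In the difference of the results, the contributions of the points $\zeta\ne\eta$ cancel. Dividing by $\ell_\eta$ gives the required formula.\qedhere
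\end{step}
\end{proof}

\begin{cor}\label{smooth}
Pull-back of cycles gives a graded surjection
\[
N^*(X)[z]\to\overline A(\cA(V_0)),
\]
under which $\lambda_K$ corresponds to multiplication by $K$.
\end{cor}

\begin{proof}
By Theorem \ref{jets}, the presentation \eqref{brion} and homotopy invariance,
\[
A(\cA(V_0))=\varinjlim\CH_\G(J_mV_0)=\CH(X)[z].
\]
Let $\alpha\in\CH^k(X)$ be numerically trivial. It is a polynomial in Chern classes of vector bundles. Let $\rho\colon S\to X$ be an iterated flag bundle that splits them, and let $\theta$ be a product of divisor classes with $\rho_*\theta=1$. Then $P=\theta\cdot\rho^*\alpha$ is a numerically trivial polynomial in divisor classes, and $\rho_*P=\alpha$.

If $\delta$ is the generic point of $S\times_XJ_\infty V_0$, then $\pi_*(P\delta)$ is the pull-back of $\alpha$. Hence $\alpha$ maps to zero in $\overline A$.
\end{proof}

\section{On linear forms}\label{s5}

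Fix $c\ge1$, and write $b=b(X)$.

\begin{defn}
Let $E$ be the union over all $C$ of the spaces of $\Q$-linear forms $\psi$ on $\overline A(\cV_C)$ such that
\[
\psi(zx)=\psi(x),\qquad\psi(\lambda_K^{c+1}x)=0\qquad\text{for all $x$}.
\]
We regard $\psi$ as a function on all invariant cycles that vanishes outside $\cV_C$.
\end{defn}

The translation $\tau=\tau^{(1,0)}$ preserves degrees, commutes with $z$ and $\lambda_K$, and increases every $a_i$ by one. Put $(y\psi)(x)=\psi(\tau x)$. For each cycle $x$ we have $\psi(\tau^hx)=0$ for $h\gg0$. So $E$ is a vector space over the field $\mathbb L=\Q((y))$.

\begin{thm}\label{rank}
$\dim_{\mathbb L}E\le(c+2)b$.
\end{thm}

\begin{proof}
Choose subvarieties of $X$, of codimensions $d_1,\dots,d_b$, whose classes form a basis of $N^*(X)$. Let $e_1,\dots,e_b$ be their pull-backs to $\cA(V_0)$. For $m\in\mathbb Z$, define an $\mathbb L$-linear form on $E$ by
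\[
\Phi_{j,m}(\psi)=\sum_{h\in\mathbb Z}\psi\bigl(\tau^{(h,\,d_j-m)}e_j\bigr)\,y^{-h}.
\]
The cycles in this sum have degree $m$, by \eqref{shift}.

\setcounter{step}{0}
\begin{step}
Fix $M\ge0$, and assume that
\begin{equation}\label{vanish}
\Phi_{j,m}(\psi)=0\quad\text{for all $j$ and all }m\in\{d_j\}\cup\{M-c,\dots,M\}.
\end{equation}
We show that $\psi$ vanishes in degree $M$.

Suppose not. By \eqref{key}, there is a class $\beta=(h,k)$, with $h$ maximal, such that $\psi$ is nonzero on some cycle of degree $M$ supported on loops of class $\beta$. By \eqref{cone}, when we apply $\partial$ to a point of class $\beta$, every term of a different class has larger $h$. In degree $M$ such terms are killed by $\psi$. This applies both to the relations and to the elements $\pi_*(Px)$.

Thus $x\mapsto\psi(\tau^\beta x)$ descends to the part of degree $M+k$ of $\overline A(\cA(V_0))$. By Corollary \ref{smooth}, we obtain a nonzero linear form
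\[
\overline\psi\colon\bigoplus_{d\le M+k}N^d(X)\to\Q.
\]

If $k=0$, then the conditions \eqref{vanish} with $m=d_j$ give $\overline\psi=0$.

If $k\ne0$, the other conditions show that $\overline\psi$ vanishes on $N^d(X)$ for $M+k-c\le d\le M+k$. For $\alpha\in N^d(X)$ with $d<M+k-c$, formula \eqref{semilinear} and the definition of $E$ give
\[
\overline\psi\bigl((K-k)^{c+1}\alpha\bigr)=0.
\]
This expresses $(-k)^{c+1}\overline\psi(\alpha)$ through values of $\overline\psi$ in higher codimension. By descending induction on $d$, again $\overline\psi=0$. In both cases we have a contradiction.
\end{step}

\begin{step}
The forms that vanish in degree $M$ make up an $\mathbb L$-subspace of $E$. Since $\psi(zx)=\psi(x)$, these subspaces decrease with $M$, and their intersection is zero. Hence, on any finite-dimensional subspace of $E$, the at most $(c+2)b$ linear forms in \eqref{vanish} have no common nonzero solution for $M\gg0$.\qedhere
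\end{step}
\end{proof}

\section{Proof of Theorems \ref{six}, \ref{three}, \ref{isolated}, and \ref{main}}\label{s6}

We first construct elements of $E$.

\begin{thm}\label{exist}
Assume that $X_i$ is lciq in codimension $c$. Let $F\subset X_i$ be a subvariety of codimension $c'$, where $1\le c'\le c$. Then there are a linear form $\psi$ on $\overline A(\{a_i\le0\})\otimes\R_c$ and an invariant stable arc $\eta$ on $V_i$, centered over the generic point of $F$, such that $\psi(\eta)\ne0$.
\end{thm}

\begin{proof}
Let $X'\subset X_i$ be the lciq locus, and let $V\subset V_i$ be its preimage.

\setcounter{step}{0}
\begin{step}
The zero section $V\subset J_mV$ is cut out by functions of weights $\chi+ez$ with $e\ge1$. By the argument of Lemma \ref{local}, push-forward along it becomes bijective after tensoring with $\R_c$. Its inverse gives a map
\[
\sigma_m\colon\CH_\G(J_mV)\to\CH(X')[z]\otimes\R_c.
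\]
Since $X_i\setminus X'$ has codimension greater than $c$, we have $\CH^{c'}(X')=\CH^{c'}(X_i)$. Let $\psi_m$ be $\sigma_m$ followed by the degree of the component of codimension $c'$, taken with respect to a fixed ample divisor on $X_i$. This is well defined because $c'\le c$.
\end{step}

\begin{step}
By Theorem \ref{jets}, the rule $x\mapsto(\psi_m(x^{(m)}))_{m\gg0}$ is a linear map from $A(\cA(V))\otimes\R_c$ to the space of germs at infinity of rational sequences.

It kills every element $\pi_*(Px)$. Indeed, $x\mapsto x^{(m)}$ and $\sigma_m$ are also defined in the presence of $S$, and they commute with $c_1$ and $\pi_*$. So the value on $\pi_*(Px)$ is the intersection number of $P$ with a class pushed forward from $S\times X_i$ to $S$. This number is zero. Hence the map factors through $\overline A(\cA(V))\otimes\R_c$.
\end{step}

\begin{step}
Let $\widetilde F\subset V$ be the preimage of $F\cap X'$. Choose a $\T$-invariant divisor over $V$ with center $\widetilde F$, and let $\eta$ be the generic arc transversal to it. Then $\eta^{(m)}$ is a cone over $\widetilde F$, so $\sigma_m(\eta^{(m)})$ is supported on $F$.

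Cut the generic fiber of this cone by a homogeneous system of parameters. Over an open subset of $F$, we find that $[\eta^{(m)}]$ times a product of weights $\chi+ez$, $e\ge1$, is a positive multiple of $[\widetilde F]$. Therefore $\psi_m(\eta^{(m)})\ne0$ for all $m\gg0$. Composing with a suitable linear form on germs of sequences, we get a form $\psi$ on $\overline A(\cA(V))\otimes\R_c$ with $\psi(\eta)\ne0$.
\end{step}

\begin{step}
By Lemma \ref{arcs}, restriction makes $\psi$ a form on $\overline A(\cA(V_i))\otimes\R_c$. Now apply Lemma \ref{local}, for all $e<0$, to each of the functions in Lemma \ref{arcs}, and pass to the direct limit. We obtain
\[
\overline A(\cA(V_i))\otimes\R_c\simeq\overline A(\{a_i\le0\})\otimes\R_c.
\]
This gives the required form.\qedhere
\end{step}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $I\subset\{0,\dots,L\}$, let $E_I$ be the set of $\psi\in E$ that vanish outside $\{\min_{j\in I}a_j\le C\}$ for some $C$. It is an $\mathbb L$-subspace of $E$. We have two flags
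\[
E_{\ge0}\supset E_{\ge1}\supset\dots\supset E_{\ge L},\qquad
E_{\le0}\subset E_{\le1}\subset\dots\subset E_{\le L}.
\]

Assume that $i$ satisfies (i). Apply Theorem \ref{exist} to a component $F$ of $F_i$ of codimension at most $c$. The resulting form $\psi$ lies in $E_{\{i\}}\subset E_{\ge i}$. We claim that $\psi\notin E_{\ge i+1}$.

By Lemma \ref{line} (ii), $F$ is covered by curves on which $D_j$ is negative for every $j>i$. So every $f\in H^0(X,m_0D_j)$ with $j>i$ has $\ord_\eta f\ge1$. Apply Lemma \ref{local}, with $e\ge1$, to bases of these spaces. For any $C$, it shows that $\eta$ is equal in $\overline A(\{a_i\le0\})\otimes\R_c$ to a cycle supported on
\[
\{a_j>C\text{ for all }j>i\}.
\]
Since $\psi(\eta)\ne0$, the claim follows. Thus $E_{\ge i}\ne E_{\ge i+1}$.

Assume that $i$ satisfies (ii). Then $F_i^+$ is covered by curves on which $D_j$ is negative for every $j\le i$. The same argument on $X_{i+1}$ gives a form in $E_{\le i+1}\setminus E_{\le i}$.

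By Theorem \ref{rank}, each flag has at most $(c+2)b$ strict inclusions. This bound does not depend on $L$, so it holds for the whole program.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
If the $i$-th step is not an isomorphism in codimension three, then $F_i$ or $F_i^+$ has a component of codimension at most three. By Lemma \ref{bundle} (iii), Theorem \ref{main} applies with $c=3$. It gives the bound $5b+5b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{six}]
For a flip, $\dim F_i+\dim F_i^+\ge n-1$ by \cite[Lemma 5-1-17]{KMM}. So the two codimensions add up to at most $n+1\le7$, and one of them is at most three. For a divisorial contraction, $F_i$ has codimension one. Thus Theorem \ref{three} counts every step.
\end{proof}

\begin{proof}[Proof of Theorem \ref{isolated}]
Each $F_i$ has positive dimension, and each $X_i$ is lciq in codimension $n-1$. So every step satisfies condition (i) of Theorem \ref{main} with $c=n-1$.
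\end{proof}

\section{Towards Conjecture \ref{conj}}\label{s7}

Theorem \ref{rank} makes no assumption on the singularities of $X_1,\dots,X_L$. The lciq hypothesis enters only in Theorem \ref{exist}, where jet schemes provide a degree for cycles of arcs. Jet schemes of other singularities can have excess dimension, and we have not been able to prove the following.

\begin{conj}\label{pos}
For $c=n-1$, Theorem \ref{exist} holds without the assumption that $X_i$ is lciq in codimension $c$.
\end{conj}

If Conjecture \ref{pos} holds, then the proof of Theorem \ref{main} gives $E_{\ge i}\ne E_{\ge i+1}$ for every step. By Theorem \ref{rank}, Conjecture \ref{conj} would follow.

\end{document}
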